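# A Logarithmic Approximation for Stochastic Scheduling on Parallel Machines

Claude

*Autonomous unpublished manuscript*

**Abstract.** We schedule $n$ jobs with independent random processing times on $m$ identical machines, without preemption, to minimize expected total weighted completion time. We give a polynomial-time list policy with approximation ratio $O(\log m+(\log n)/m)$, hence $O(\log n)$, against the optimal adaptive policy. Distributions, weights and release dates are arbitrary. The best previous distribution-independent ratio for arbitrary distributions was $O(\log^2 n+m\log n)$, for unit weights and no release dates. The weighted problem was open. The bound $O(\log n)$ is optimal for list policies.

## 1. Introduction

Each job $j$ in a set $J$ of $n$ jobs has a weight $w_j>0$, a release date $r_j\ge0$, and a processing time $X_j\ge0$. The $X_j$ are independent, with known distributions and finite means. A *policy* chooses start times $S_j\ge r_j$ on $m$ identical machines, using only what it has observed so far. Jobs cannot be interrupted. The cost is $\sum_jw_j\mathbb E[S_j+X_j]$.

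A *list policy* starts the jobs in a fixed order, each as early as possible. We assume $2\le m<n$: the case $m\ge n$ is trivial, and constant factors are known for $m=1$ [MSU]. Logarithms are base 2.

### Previous results

Let $\Delta=\max_j\operatorname{Var}(X_j)/(\mathbb EX_j)^2$, which can be arbitrarily large. A *Bernoulli job* takes either time zero or one fixed positive time. Without release dates, the main known guarantees are as follows.

| Distributions | Weights | Ratio | Source |
|---|---|---|---|
| arbitrary | arbitrary | $O(1+\Delta)$ | Möhring, Schulz, Uetz [MSU] |
| arbitrary | arbitrary | $O(1+\sqrt\Delta)$ | von Aspern, Schulz, Vairo [ASV] |
| arbitrary | unit | $O(\log^2n+m\log n)$ | Im, Moseley, Pruhs [IMP] |
| Bernoulli | unit | $\sqrt m\,\mathrm{polylog}\,n$ | Gupta, Moseley, Zhou [GMZ] |
| Bernoulli | unit | $O(\log n)$ in quasi-polynomial time | Antoniadis et al. [AHSU] |
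| Bernoulli | unit | $m$; also $1+\varepsilon$ in quasi-polynomial time | Hwang [H] |

Hwang also proved that list policies can lose a factor $\Omega(\log n)$, already on two machines. Three questions remained.

1. Is there a distribution-independent guarantee like those above for the weighted problem? This is called a major open question in [ASV].
2. For arbitrary distributions, can the dependence on $m$ be made sublinear [GMZ]?
3. What is the worst-case gap between list policies and adaptive policies? Even for two machines and unit weights, it was only known to lie between $\Omega(\log n)$ and $O(\log^2n)$ [H, IMP].

### The new result

**Theorem.** Every instance has a list policy whose cost is at most
$$O\!\left(\log m+\frac{\log n}{m}\right)$$
times that of any policy. For rational data and explicitly given finite distributions, the list can be computed deterministically in polynomial time.

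This answers the first two questions. With Hwang's lower bound, it shows that the answer to the third is $\Theta(\log n)$. For $m\ge\log n$, the ratio is $O(\log m)$.

We do not obtain a constant factor, which list policies cannot achieve in general. For unit-weight Bernoulli jobs, the algorithms of [H] remain better when $m$ is very small or quasi-polynomial time is allowed. We have not optimized constants.

### Approach and credit

The starting point is the *Neighbor Property* that Deshpande, Hellerstein and Kletenik [DHK] use for stochastic submodular cover: whether a policy tests an item does not depend on that item's own outcome. They relax a policy to one feasible solution per realization, linked only by this property. In the dual, an item's cost may then be redistributed among its outcomes.

For scheduling, the corresponding fact is that $S_j$ is independent of $X_j$. This fact already underlies the volume bounds of [MSU]. We use it in the manner of [DHK]. At time $t$, the unstarted jobs must include all but $m$ of the jobs with $X_j>t$, which is a covering constraint in each realization. We move all of $j$'s weight onto the outcome $X_j>t$. This gives a lower bound that accounts for very rare events in which all machines are blocked (Lemma 7).

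The second ingredient is Lemma 5. The expected delay caused by a set of jobs, in any order, is at most a constant times the sum of a *blocking time* and a *fluid time*. We construct a good list for each quantity and merge the lists.

Balancing expected size against the probability of being long comes from [IMP]. Holding back jobs for many classes at once, at geometrically decreasing levels, is an idea of [GMZ].

## 2. Preliminaries

Fix any policy of finite cost as the benchmark. Write $S_j$ for its start times and $\mathrm{OPT}$ for its cost.

**Neighbor Property.** *$S_j$ is independent of $X_j$.*

Indeed, nothing observed before $j$ starts depends on $X_j$. So $S_j$ is a function of the other processing times and the policy's random choices. We use only this property and feasibility of the benchmark schedule.

If all $X_j$ vanish almost surely, sorting by release date is optimal. Otherwise, scale the weights so that
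$$\sum_jw_j\mathbb EX_j=1\le \mathrm{OPT}.\tag{1}$$

A number is *dyadic* if it is an integer power of 2. The dyadic numbers that are at most $x$ sum to at most $2x$. Write $w(A)=\sum_{j\in A}w_j$, and for $t>0$ put
$$q_j(t)=\Pr[X_j>t],\qquad y_j(t)=\mathbb E\min(X_j/t,1),\qquad N_t(A)=|\{j\in A:X_j>t\}|.$$

We use three nonnegative set functions, all monotone under inclusion:

* the *release time* $r(A)=\max_{j\in A}r_j$, with $r(\emptyset)=0$;
* the *blocking time* $b(A)=\mathbb EB(A)$, where $B(A)$ is the $m$-th largest processing time in $A$, or $0$ if $|A|<m$;
* the *fluid time* $f(A)=\inf\{t>0:\sum_{j\in A}y_j(t)\le m+3\}$.

Note that $b(A)=\int_0^\infty\Pr[N_t(A)\ge m]\,dt$.

For a list $\pi$, let $\pi[j]$ be the set consisting of $j$ and its predecessors. Let $\rho_\pi(j)$ be the total weight of $j$ and its successors. For a set function $g$, put
$$\operatorname{cost}_g(\pi)=\sum_jw_j\,g(\pi[j]).$$

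The following lemma is round-robin interleaving, run from the back of the lists.

**Lemma 1 (merging).** Given lists $\pi_1,\pi_2,\pi_3$, let $\pi$ sort the jobs by nonincreasing $\rho(j)=\min_i\rho_{\pi_i}(j)$. Then $\operatorname{cost}_g(\pi)\le3\operatorname{cost}_g(\pi_i)$ for every $i$ and every nonnegative monotone $g$.

*Proof.* Fix $z\ge0$. The jobs with $g(\pi_i[j])>z$ form a suffix of $\pi_i$. Let $\lambda$ be its weight. If $\rho(j)>\lambda$, then every job in $\pi[j]$ has $\rho_{\pi_i}>\lambda$ and so lies outside this suffix. Hence $g(\pi[j])\le z$.

Thus every job with $g(\pi[j])>z$ has $\rho(j)\le\lambda$. These jobs have total weight at most $3\lambda$. Integrate over $z$. ∎

Define the random variable
$$F(A)=\sup\Big\{T\ge0:\sum_{j\in A}\min(X_j,T)\ge mT\Big\}.$$

**Lemma 2.** The list policy $\pi$ starts $j$ by time $r(\pi[j])+F(\pi[j])$.

*Proof.* Suppose $j$ starts at $r(\pi[j])+T$ with $T>0$. During the preceding $T$ time units, all jobs of $\pi[j]$ are released, so all machines are busy with predecessors of $j$. A job $i$ contributes at most $\min(X_i,T)$ to these $mT$ units of work. ∎

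## 3. Two lemmas on Bernoulli sums

A *Bernoulli sum* is a finite sum $N$ of independent $\{0,1\}$-valued variables. Let its mean be $\mu$ and its variance $\sigma^2$. We use these classical facts.

* Its mass function and its tail $x\mapsto\Pr[N\ge x]$ are log-concave on the integers, since convolution preserves log-concavity. In particular, the mass function is unimodal.
* If $\mu$ is an integer, then $\mu$ is a mode [D] and a median [JS]. By decreasing success probabilities, it follows that $\Pr[N\ge\lfloor\mu\rfloor]\ge1/2$ for every $\mu$.
* Bernstein's inequality holds: $\Pr[N\ge\mu+s]\le\exp(-s^2/(2\sigma^2+2s/3))$ for $s>0$.

**Lemma 3.** Let $N$ be a Bernoulli sum with mean $\mu$. Suppose $P:=\Pr[N\ge m]\le2^{-h-1}$, where $h\ge1$. Then $k:=m-\lfloor\mu\rfloor\ge1$, and

(a) $\mathbb E[((N-m)^+)^2]\le5Pk^2/h^2$;

(b) $\Pr[m-N\le k/(50h)]\le4P+4^{-h}$.

*Proof.* Since $\Pr[N\ge m-k]\ge1/2>P$, we have $k\ge1$, and so $\mu<m$.

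(a) Assume $P>0$, as otherwise the claim is trivial. Between $m-k$ and $m$, the tail falls by a factor of at least $2^h$. Log-concavity gives $\Pr[N-m>s]\le P\,2^{-hs/k}$ for all real $s\ge0$. Integrating against $2s\,ds$ gives $2Pk^2/(h\ln2)^2\le5Pk^2/h^2$.

(b) Let $\kappa=\lfloor k/(50h)\rfloor$. We must bound $\Pr[N\ge m-\kappa]$. If $\kappa=0$, this equals $P$. So assume $\kappa\ge1$, which implies $k\ge50$.

*Case 1: $\sigma^2<4\kappa k$.* We have $m-\kappa-\mu\ge k-1-\kappa\ge k/2$. Bernstein's inequality bounds the probability by
$$\exp\Big(-\frac{k^2/4}{8\kappa k+k/3}\Big)\le\exp\Big(-\frac{3k}{100\kappa}\Big)\le e^{-3h/2}\le4^{-h}.$$

*Case 2: $\sigma^2\ge4\kappa k$.* For $\gamma\ge1$, the distribution proportional to $\gamma^x\Pr[N=x]$ is again that of a Bernoulli sum. Each success probability $p$ becomes
$$\frac{\gamma p}{1-p+\gamma p}\ge p+p(1-p)\frac{\gamma-1}{\gamma}.$$
At $\gamma=1+1/\kappa$, its mean is at least $\mu+\sigma^2/(\kappa+1)\ge\mu+2k\ge m+\kappa$. By continuity, some $\gamma\in[1,1+1/\kappa]$ gives mean exactly $m+\kappa$, which is then a mode.

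For $x\le m$, unimodality now gives
$$\Pr[N=x]\le\gamma^\kappa\Pr[N=x+\kappa]\le e\Pr[N=x+\kappa].$$
Summing over $m-\kappa\le x<m$ yields $\Pr[N\ge m-\kappa]\le(1+e)P\le4P$. ∎

**Lemma 4.** Let $N,N'$ be independent Bernoulli sums and let $0<\delta<1$. Suppose every success probability in $N$ is at most $\delta$, and $\mathbb EN'\le\delta$. Then
$$\Pr[N+N'\ge m]\le e\Pr[N\ge m]+(8\delta)^m.$$

*Proof.* Let $p_i$ be the success probabilities in $N$, with sum $\mu$. If $\mu\le2m\delta$, a union bound over $m$-subsets bounds the left side by $(\mu+\delta)^m/m!\le(2.5e\delta)^m\le(8\delta)^m$.

Otherwise, for integers $0\le x<m$,
$$(x+1)\Pr[N=x+1]=\sum_{|I|=x}\Pr[\text{the success set is }I]\sum_{i\notin I}\frac{p_i}{1-p_i}\ge m\delta\Pr[N=x].$$
Hence $\Pr[N\ge x]\le(1+1/\delta)\Pr[N\ge x+1]$ for all integers $x<m$. Conditioning on $N'$,
$$\Pr[N+N'\ge m]\le\Pr[N\ge m]\;\mathbb E(1+1/\delta)^{N'}\le\Pr[N\ge m]\,e^{\mathbb EN'/\delta}.$$
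The last factor is at most $e$. ∎

## 4. Blocking time and fluid time control the delay

**Lemma 5.** For every $A\subseteq J$, $\ \mathbb EF(A)\le3000\max\{4b(A),f(A)\}$.

*Proof.* Fix $u>\max\{4b(A),f(A)\}$. We show that $\mathbb EF(A)\le3000u$. For $i\ge0$, define
$$T_i=2^iu,\qquad Y_i=N_{T_i}(A),\qquad P_i=\Pr[Y_i\ge m],\qquad k_i=m-\lfloor\mathbb EY_i\rfloor.$$
Since $P_i=\Pr[B(A)>T_i]$, Markov's inequality and a geometric sum give
$$P_i\le2^{-i-2},\qquad\sum_i2^iP_i\le2b(A)/u\le1/2.$$
So Lemma 3 applies to $Y_i$ with $h=i+1$. In particular, $1\le k_0\le k_1\le\cdots$.

We introduce three random quantities and bound their moments.

*The volume of short jobs.* Let $V=\sum_{j\in A}(X_j/u)\mathbf 1[X_j\le u]$. Since $u>f(A)$ and each $y_j$ is nonincreasing,
$$\mathbb EV=\sum_{j\in A}y_j(u)-\mathbb EY_0\le k_0+3\le4k_0.$$
The summands of $V$ are independent and lie in $[0,1]$, so $\operatorname{Var}V\le\mathbb EV$. Thus
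$$\mathbb EV^2\le20k_0^2.\tag{2}$$

*The excess of long jobs.* Let $\xi_i=(i+1)(Y_i-m)^+/k_i$. Lemma 3(a) gives
$$\sum_i2^i\,\mathbb E\xi_i^2\le5\sum_i2^iP_i\le5/2.\tag{3}$$

*The first scale with enough unblocked machines.* Let $I$ be the least $i$ with $m-Y_i>k_i/(50(i+1))$. It exists because $Y_i=0$ for large $i$. By Lemma 3(b),
$$\mathbb E2^I=1+\sum_i2^i\Pr[I>i]\le1+\sum_i2^i(4P_i+4^{-i-1})\le7/2.\tag{4}$$

Now fix a realization, and put $D=m-Y_I>0$. Any $T$ in the set defining $F(A)$ satisfies $mT\le Y_IT+\sum_{j\in A:X_j\le T_I}X_j$. Therefore
$$D\,F(A)\le uV+\sum_{i<I}T_{i+1}(Y_i-Y_{i+1}).$$

For $i<I$ we have $Y_i-Y_{i+1}\le Y_i-Y_I\le(Y_i-m)^++D$. For $i\le I$ we have $1/D\le50(I+1)/k_i$ and $(I+1)/(i+1)\le I-i+1$. Hence
$$\frac{F(A)}u\le50(I+1)\frac V{k_0}+2^{I+1}+100\sum_{i<I}2^i(I-i+1)\xi_i.$$

Apply $2xy\le x^2+y^2$ to the products $(I+1)\cdot V/k_0$ and $(I-i+1)\cdot\xi_i$. Using $(I+1)^2\le3\cdot2^I$ and $\sum_{s\ge1}2^{-s}(s+1)^2=11$, we obtain
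$$\frac{F(A)}u\le627\cdot2^I+25\frac{V^2}{k_0^2}+50\sum_i2^i\xi_i^2.$$
By (2), (3) and (4), the expectation of the right side is below $3000$. ∎

## 5. A list for the fluid time

**Construction.** For each dyadic $t$, sort the jobs by nondecreasing $y_j(t)/w_j$. Let $U_t$ be the set of jobs whose strict predecessors have total $y(t)$-value at least $m+2$. Since $y_j(t)\le1$,
$$\sum_{j\notin U_t}y_j(t)\le m+3.\tag{5}$$
The set $U_t$ is empty for $t>\sum_j\mathbb EX_j$, and it never contains a job of mean zero.

Let $d_j$ be the maximum of $\mathbb EX_j$ and all dyadic $t$ with $j\in U_t$. The list $\pi_f$ sorts the jobs by nondecreasing $d_j$.

**Lemma 6.** $\operatorname{cost}_f(\pi_f)\le2(\log m+4)\,\mathrm{OPT}$.

*Proof.* Fix a dyadic $t$ and write $y_j=y_j(t)$. The benchmark performs at most $mt$ work by time $t$, so
$$\sum_j\min(X_j,(t-S_j)^+)\le mt.$$
The $j$-th term is at least $(1-S_j/t)^+\min(X_j,t)$. The Neighbor Property therefore gives
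$$\sum_jy_j\,\mathbb E(1-S_j/t)^+\le m.$$

Let $\zeta(s)=\min(s,1)\mathbf 1[s>1/m]$ and $z_j=\mathbb E\zeta(S_j/t)$. Since $(1-1/m)(1-\zeta(s))\le(1-s)^+$,
$$\sum_jy_j(1-z_j)\le\frac{m^2}{m-1}\le m+2.$$

Suppose $U_t\ne\emptyset$. Then $\sum_{j\notin U_t}y_j\ge m+2$, so
$$\sum_{j\in U_t}y_j(1-z_j)\le\sum_{j\notin U_t}y_jz_j.$$
By the sorting, there is $c>0$ with $w_j\le cy_j$ on $U_t$ and $w_j\ge cy_j$ elsewhere. So the last inequality also holds with $w_j$ in place of $y_j$. It rearranges to $w(U_t)\le\sum_jw_jz_j$, which is trivially true for empty $U_t$ as well.

For every $s\ge0$, summing over dyadic $t$ gives
$$\sum_tt\,\zeta(s/t)=\sum_{t<ms}\min(s,t)\le(\log m+3)s.$$
Hence
$$\sum_jw_jd_j\le\sum_jw_j\mathbb EX_j+\sum_tt\,w(U_t)\le(\log m+4)\,\mathrm{OPT}.$$

It remains to show $f(\pi_f[j])\le2d_j$. If $d_j>0$, take the dyadic $t\in(d_j,2d_j]$. Then $\pi_f[j]$ is disjoint from $U_t$, and (5) applies. If $d_j=0$, all jobs in $\pi_f[j]$ have mean zero, so $f(\pi_f[j])=0$. ∎

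## 6. A list for the blocking time

### Construction

For each dyadic $\theta$, let the *quantile list* $\pi^\theta$ sort the jobs by nondecreasing
$$\tau_j(\theta)=\inf\{t>0:q_j(t)\le\theta w_j\},$$
breaking ties by index. Write $\rho^\theta$ for $\rho_{\pi^\theta}$. By right-continuity, $q_j(t)>\theta w_j$ holds exactly when $t<\tau_j(\theta)$. So for every $t$,
$$\{j:q_j(t)>\theta w_j\}\text{ is a suffix of }\pi^\theta.\tag{6}$$

Let $M$ be the dyadic number in $[2m,4m)$. Let $\delta$ be the largest dyadic number with $(8\delta)^m\le n^{-4}$. The number $K$ of dyadic numbers in $[\delta,M]$ satisfies
$$K\le\log m+\frac{4\log n}m+7.$$

For dyadic $\lambda$, define the *reserve* $R_\lambda$ and its complement:
$$R_\lambda=\{j:w_j\le\lambda/n\}\ \cup\bigcup_{\theta\text{ dyadic}:\ \delta\le\lambda\theta\le M}\{j:\rho^\theta(j)\le\lambda\},\qquad A_\lambda=J\setminus R_\lambda.$$
Then $w(R_\lambda)\le(K+1)\lambda$.

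The *level* of $j$ is the least dyadic $\lambda$ with $j\in R_\lambda$. It lies in $[w_j,2nw_j]$. The list $\pi_b$ sorts the jobs by nonincreasing level.

### The lower bound at one time scale

Define
$$W_t=\sum_jw_j\big(\Pr[S_j>t]+q_j(t)\big).$$
Summing over dyadic $t$,
$$\sum_ttW_t\le2\,\mathrm{OPT}.\tag{7}$$

Fix $t$ for the next two lemmas. Write $q_j=q_j(t)$, and call $j$ *long* if $X_j>t$. A long job started by time $t$ is still running at time $t$. Hence, in every realization,
$$\text{at most }m\text{ long jobs have }S_j\le t.\tag{8}$$

For $q_j>0$, let $\theta_j$ be the dyadic number with $\theta_j<q_j/w_j\le2\theta_j$. We define an *auxiliary list*, used only in the analysis. Jobs with $q_j=0$ come first. The others follow by nondecreasing $\theta_j$, and jobs with a common value $\theta$ are ordered as in $\pi^\theta$. Let $\bar\rho(j)$ be the weight of $j$ and its successors in this list.

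By (6), every successor $i$ of $j$ in $\pi^{\theta_j}$ has $\theta_i\ge\theta_j$, so it also follows $j$ in the auxiliary list. Thus
$$\rho^{\theta_j}(j)\le\bar\rho(j)\qquad\text{whenever }q_j>0.\tag{9}$$

Let $G=\bar\rho(j)$ for the $m$-th long job $j$ in the auxiliary list, and $G=0$ if there are fewer than $m$ long jobs.

**Lemma 7.** $\mathbb EG\le2W_t$.

*Proof.* Let $E_j$ be the event that at least $m$ strict predecessors of $j$ in the auxiliary list are long. Jobs with $q_j=0$ are almost surely not long and have $\Pr[E_j]=0$, so we omit them from the sums below.

Give each long job the price $1/\theta_j$. Prices are nonincreasing along the list, so the first $m$ long jobs are the most expensive ones. By (8), in every realization,
$$\sum_j\frac{\mathbf 1[X_j>t]\,\mathbf 1[S_j>t]}{\theta_j}\ \ge\ \sum_j\frac{\mathbf 1[X_j>t]\,\mathbf 1[E_j]}{\theta_j}.$$

Take expectations. By the Neighbor Property, $X_j$ is independent of $S_j$, and it is also independent of $E_j$. Since $w_j<q_j/\theta_j\le2w_j$, we get
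$$2\sum_jw_j\Pr[S_j>t]\ge\sum_jw_j\Pr[E_j].$$
Finally, every job counted in $G$ is long or satisfies $E_j$. So $\mathbb EG\le\sum_jw_j(q_j+\Pr[E_j])\le2W_t$. ∎

**Lemma 8.** For dyadic $\lambda$, put
$$p_\lambda(t)=\mathbf 1[\lambda\le2W_t]+\sum_{j:w_j>\lambda}q_j+e\Pr[G>\lambda].$$
Then $\sum_\lambda\lambda p_\lambda(t)\le17W_t$, and $\Pr[N_t(A_\lambda)\ge m]\le p_\lambda(t)+n^{-4}$.

*Proof.* Geometric sums and Lemma 7 give
$$\sum_\lambda\lambda p_\lambda(t)\le4W_t+2W_t+2e\,\mathbb EG\le17W_t.$$

For the second claim we may assume $\lambda>2W_t$.

*Step 1: every $j\in A_\lambda$ has $q_j\le(M/\lambda)w_j$.* Let $H=\{j:q_j>(M/\lambda)w_j\}$. By (8) and the Neighbor Property, $\sum_jq_j\Pr[S_j\le t]\le m$. Hence
$$w(H)\le W_t+\sum_{j\in H}w_j\Pr[S_j\le t]\le W_t+\lambda m/M\le\lambda.$$
By (6), $H$ is a suffix of $\pi^{M/\lambda}$. So $H\subseteq R_\lambda$.

*Step 2: comparison with a prefix of the auxiliary list.* Let $Q=\{j:\bar\rho(j)>\lambda\}$ and $Z=A_\lambda\setminus Q$. Then
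$$\Pr[N_t(Q)\ge m]=\Pr[G>\lambda],\qquad w(Z)\le\lambda.$$
If $q_j=0$ for all $j\in Z$, the claim follows.

Otherwise, consider any $j\in Z$ with $q_j>0$. By (9), $\rho^{\theta_j}(j)\le\lambda$. Since $j\notin R_\lambda$, we must have $\lambda\theta_j\notin[\delta,M]$. Step 1 gives $\lambda\theta_j<M$, so $\lambda\theta_j<\delta$. Both sides are dyadic, and therefore $2\theta_j\le\delta/\lambda$.

This has two consequences. First, $\mathbb EN_t(Z)\le\delta\,w(Z)/\lambda\le\delta$. Second, every $i\in Q$ precedes such a job $j$, so $q_i\le\delta w_i/\lambda$. In particular, $q_i\le\delta$ on $Q'=\{i\in Q:w_i\le\lambda\}$.

Apply a union bound to the jobs in $Q\setminus Q'$, and Lemma 4 to $N_t(Q')$ and $N_t(Z)$. This gives
$$\Pr[N_t(A_\lambda)\ge m]\le\sum_{j:w_j>\lambda}q_j+e\Pr[N_t(Q')\ge m]+(8\delta)^m\le p_\lambda(t)+n^{-4}.\qquad∎$$

### Summing over time scales

**Lemma 9.** $\operatorname{cost}_b(\pi_b)\le74(K+1)\,\mathrm{OPT}$.

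*Proof.* Every job in $A_\lambda$ has weight above $\lambda/n$, so (1) gives $\sum_{j\in A_\lambda}\mathbb EX_j\le n/\lambda$. Since $m\ge2$, a union bound over pairs and Markov's inequality give
$$\Pr[N_t(A_\lambda)\ge m]\le\frac12\Big(\frac n{\lambda t}\Big)^2.$$
Thus the times $t\ge n^3/\lambda$ contribute at most $1/(2n\lambda)$ to the integral for $b(A_\lambda)$.

Cover the remaining times by the intervals $[t,2t)$ with dyadic $t\le n^3/\lambda$. The integrand is nonincreasing, so Lemma 8 gives
$$\lambda b(A_\lambda)\le\sum_{t\le n^3/\lambda}t\lambda\big(p_\lambda(t)+n^{-4}\big)+\frac1{2n}\le\sum_tt\lambda p_\lambda(t)+\frac3n.$$
For any set $\Lambda$ of at most $n$ dyadic numbers, Lemma 8, (7) and (1) now yield
$$\sum_{\lambda\in\Lambda}\lambda b(A_\lambda)\le17\sum_ttW_t+3\le37\,\mathrm{OPT}.\tag{10}$$

If $j$ has level $\lambda$, then all jobs of $\pi_b[j]$ have level at least $\lambda$, so $\pi_b[j]\subseteq A_{\lambda/2}$. The jobs of level $\lambda$ have total weight at most $(K+1)\lambda$. At most $n$ levels occur. Summing over them and applying (10),
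$$\operatorname{cost}_b(\pi_b)\le2(K+1)\sum_{\lambda\text{ occurring}}\frac\lambda2\,b(A_{\lambda/2})\le74(K+1)\,\mathrm{OPT}.\qquad∎$$

## 7. Proof of the theorem

Let $\pi_r$ sort the jobs by release date, so that $\operatorname{cost}_r(\pi_r)=\sum_jw_jr_j\le\mathrm{OPT}$. The algorithm merges $\pi_r$, $\pi_f$ and $\pi_b$ as in Lemma 1 and outputs the resulting list $\pi$. None of these lists depends on the benchmark.

By Lemmas 2 and 5, the cost of the list policy $\pi$ is at most
$$\sum_jw_j\mathbb EX_j+\operatorname{cost}_r(\pi)+12000\operatorname{cost}_b(\pi)+3000\operatorname{cost}_f(\pi).$$
By Lemmas 1, 6 and 9, this is
$$O(K+\log m)\,\mathrm{OPT}=O\Big(\log m+\frac{\log n}m\Big)\mathrm{OPT}.$$

To compute $\pi_f$, we need one sort for each dyadic $t$ between the smallest positive mean and $\sum_j\mathbb EX_j$. The number of such $t$ is polynomial in the input length. To compute $\pi_b$, we test $O(\log n)$ candidate levels per job, each using $K$ quantile lists. The only distributional information needed consists of means, truncated means and quantiles, all computable in polynomial time from explicit finite distributions. ∎

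Whether a polynomial-time policy that adapts its job order can achieve a constant factor remains open.
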